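# Zero diffusion–dispersion limits: uniqueness of the nonclassical limit for the cubic flux, and the sharp threshold for KdV–Burgers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the modified KdV–Burgers equation with balanced diffusion and positive dispersion, we prove that the whole family of solutions converges, for arbitrary data in $L^2\cap L^4$. The limit may contain undercompressive shocks. We characterize it by an admissibility condition that needs no traces, and prove uniqueness and stability in this class. For the KdV–Burgers equation, we prove that strong convergence to the entropy solution holds exactly when $\delta=o(\varepsilon)$, far beyond the classical range $\delta=O(\varepsilon^2)$.

## 1. Introduction

Consider, along a sequence $\varepsilon\to0+$, $0\ne\delta\to0$, the solutions $u^\varepsilon$ of
$$u_t+f(u)_x=\mathcal Lu,\qquad \mathcal L=\varepsilon\partial_x^2+\delta\partial_x^3,\qquad u(\cdot,0)=u_0^\varepsilon. \tag{1}$$

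### Previous results

Schonbek [20] proved that a subsequence converges strongly to a weak solution when $\delta=O(\varepsilon^2)$, for the Burgers flux and for odd powers. Kondo and LeFloch [15] treated Lipschitz fluxes, and Hwang and Tzavaras [12] gave a kinetic approach. For $\delta=o(\varepsilon^2)$ the limit is Kruzhkov's solution. Two questions remained.

*Is the limit unique when $\delta\sim\varepsilon^2$?* Kondo and LeFloch conjectured that the whole family converges, and noted that this requires a uniqueness theorem for nonclassical solutions [15, after Theorem 2.2]. The standard model is $f=u^3$ with $\delta>0$. Its travelling waves, which include undercompressive ones, were classified by Jacobs, McKinney and Shearer [13]. Nonclassical Riemann and $BV$ solutions were constructed in [10, 1]. The uniqueness theorem of Baiti, LeFloch and Piccoli [2] concerns $BV$ solutions with prescribed jumps, and assumes that a continuous semigroup exists. It does not identify the limits of (1), which were not known to be $BV$ or to obey the jump rules of the travelling waves. Stability theorems such as [11] concern perturbations of particular waves.

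*Is $\delta=O(\varepsilon^2)$ necessary for strong convergence?* This is asserted in [15] and [16, §3.2]. However, Perthame and Ryzhik [19] showed that KdV–Burgers *travelling waves* converge strongly when $\delta=o(\varepsilon)$. I know of no such result for general data. The recent limit theorem of Chen, Eun, Kang and Shen [4] concerns perturbations of one shock with $\delta\sim\varepsilon^2$.

### New results

Fix $T>0$, and put $S=\mathbb R\times[0,T]$ and $S^\circ=\mathbb R\times(0,T)$.

**Definition.** Let $\alpha>0$. A function $u\in L^\infty(0,T;L^2\cap L^4)\cap L^5_{loc}(S)$ is an *$\alpha$-admissible solution* of $u_t+(u^3)_x=0$ with datum $u_0$ if the following hold.

- **(P)** There is a potential $h\in C(S)$ with $h_x=u$, $h_t=-u^3$ and $\partial_xh(\cdot,0)=u_0$ in distributions.
- **(E)** $(u^2/2)_t+(3u^4/4)_x\le0$ in $\mathcal D'(S^\circ)$.
- **(K)** For every smooth $\phi$, at points of $S^\circ$,
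$$(\phi_x+\alpha)(\phi_t+\phi_x^3)\le0\quad\text{at local maxima of }h-\phi,$$
$$(\phi_x-\alpha)(\phi_t+\phi_x^3)\le0\quad\text{at local minima of }h-\phi.$$

The class is invariant under $u\mapsto-u$.

**Theorem 1 (well-posedness).** Every $u_0\in L^2\cap L^4$ has exactly one $\alpha$-admissible solution. Let $u,\tilde u$ be $\alpha$-admissible, with potentials $h,\tilde h$ and $L^\infty_tL^4_x$ norms at most $M$. If $\theta=\sup|h(\cdot,0)-\tilde h(\cdot,0)|<\infty$, then
$$\sup_S|h-\tilde h|\le2\theta+M(\theta/\alpha)^{3/4}. \tag{2}$$

**Theorem 2 (the whole family converges).** Let $f=u^3$, $\delta>0$, and
$$\alpha_\varepsilon:=\frac{\sqrt2\,\varepsilon}{3\sqrt\delta}\longrightarrow\alpha\in(0,\infty).$$
Let $u_0^\varepsilon\rightharpoonup u_0$ be Schwartz functions with $\|u_0^\varepsilon\|_2+\|u_0^\varepsilon\|_4+\sqrt\delta\|\partial_xu_0^\varepsilon\|_2\le C$. Then $u^\varepsilon$ converges to the $\alpha$-admissible solution with datum $u_0$, in $L^s_{loc}(S)$ for every $s<6$.

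**Theorem 3 (sharp threshold).** Let $f=u^2/2$, with $\delta$ of either sign. Let $u_0^\varepsilon\rightharpoonup u_0$ be Schwartz functions bounded in $L^2\cap L^\infty$, and let $u$ be the Kruzhkov solution with datum $u_0$. If $\delta/\varepsilon\to0$, then $u^\varepsilon\to u$ in $L^s_{loc}(\mathbb R\times[0,\infty))$ for every $s<3$. Conversely, if this convergence holds and $u_0\neq0$, then $\delta/\varepsilon\to0$.

Theorem 2 establishes the convergence conjectured in [15] for the standard cubic model. The proof uses the algebra of that flux. The conjecture for general Lipschitz fluxes, as stated in [15], and the cubic case with $\delta<0$ are not treated here.

### Condition (K) contains the kinetic relation

At a shock with $u_->u_+$, condition (E) says $u_-+u_+\ge0$. The superdifferential of $h$ consists of the pairs $(c,-L(c))$ with $c\in[u_+,u_-]$, where $L$ is the chord of the cubic. Since
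$$c^3-L(c)=(c-u_-)(c-u_+)(c+u_-+u_+),$$
condition (K) says that $(c+\alpha)(c+u_-+u_+)\ge0$ on $(u_+,u_-)$. Together, these conditions mean
$$\max(-\alpha,-u_-/2)\le u_+<u_-,\qquad\text{or}\qquad u_->2\alpha\ \text{ and }\ u_+=\alpha-u_-.$$
These are the shocks of [13, 10], with limiting cases included.

For example, take $U>2\alpha$ and $u_0=U1_{(-1,0)}+(\alpha-U)1_{(0,1)}$. For short times, the limit in Theorem 2 consists of a rarefaction, an undercompressive shock and a classical shock. It is not Kruzhkov's solution.

## 2. Conventions

For both fluxes, (1) has global smooth solutions that are Schwartz in $x$. We use this standard fact, basic Young measure theory, and the classical theory of the Burgers equation [7, 9]. Local spaces on $S$ include $t=0$.

If $h$ has modulus of continuity $\omega$ in $x$, then averaging over $[x,x+r]$ gives
$$|h(x,t)-h(x,s)|\le2\omega(r)+\frac1r\int_s^t\!\!\int_x^{x+r}|h_t|. \tag{3}$$
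So a common modulus in $x$ and a bound on $h_t$ in $L^m_{loc}$, $m>1$, give local equicontinuity. If $h_t\in L^1(S)+L^2(S)$, then $h$ is uniformly continuous, and $h(x,t)-h(x,0)\to0$ as $|x|\to\infty$, uniformly in $t$.

A continuous $U$ is a (viscosity) *subsolution* of $U_t+G(U_x)=0$ if $\psi_t+G(\psi_x)\le0$ at local maxima of $U-\psi$, for all smooth $\psi$. A *supersolution* satisfies the opposite inequality at local minima.

**Comparison principle** [6]. *Let $G$ be continuous and $O\subset\mathbb R\times(0,t_1)$ be open. Let $U,W\in C(\overline O)$ be a subsolution and a supersolution in $O$. Suppose $U\le W$ on $\partial O\cap\{t<t_1\}$, and $\limsup_{|x|\to\infty}(U-W)\le0$ uniformly in $t$. Then $U\le W$ in $O$.*

Otherwise $U-W-\eta/(t_1-t)$ has a positive interior maximum for small $\eta>0$, which doubling of variables excludes. No growth condition on $G$ is needed.

## 3. Limits for the cubic flux are admissible

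We show that, under the hypotheses of Theorem 2, every subsequence has a further subsequence converging to an $\alpha$-admissible solution.

### Compactness

Set $e=u^4/4+\delta u_x^2/2$. Solutions of (1) satisfy
$$(u^2/2)_t+\big(\tfrac34u^4+\tfrac32\delta u_x^2\big)_x=\mathcal L(u^2/2)-\varepsilon u_x^2, \tag{4}$$
$$e_t+\big(\tfrac12u^6+6\delta u^2u_x^2+\tfrac32\delta^2u_{xx}^2\big)_x=\mathcal Le-3\varepsilon u^2u_x^2-\varepsilon\delta u_{xx}^2. \tag{5}$$
Integration bounds $u^\varepsilon$ in $L^\infty_t(L^2\cap L^4)$ and $e$ in $L^\infty_tL^1_x$. It also bounds $\sqrt\varepsilon u^\varepsilon_x$ and $\sqrt{\varepsilon\delta}\,u^\varepsilon_{xx}$ in $L^2(S)$. The flux in (5) is nonnegative, so multiplying by $1-\tanh x$, as in Kato's smoothing estimate [14], bounds $u^\varepsilon$ in $L^6_{loc}(S)$.

The next step is the standard one [20]. For $j=0,1,2$, let $\eta_j'(u)=(3u^2)^je^{-u^2}$. For $j=0,1$,
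$$\eta_j(u)_t+\eta_{j+1}(u)_x=\big(\eta_j'(u)(\varepsilon u_x+\delta u_{xx})\big)_x-\eta_j''(u)(\varepsilon u_x^2+\delta u_xu_{xx}).$$
The first term on the right tends to zero in $H^{-1}$, the second is bounded in $L^1$, and the $\eta_j$ are bounded. By Murat's lemma and the div–curl lemma [7], the Young measure $\nu$ of a subsequence satisfies, almost everywhere,
$$\iint\Big[\int_a^b\eta_0'\int_a^b\eta_2'-\Big(\int_a^b\eta_1'\Big)^2\Big]\,d\nu(a)\,d\nu(b)=0.$$
By Cauchy–Schwarz, the bracket is positive for $a\ne b$. So $\nu$ is a point mass, and $u^\varepsilon\to u$ in $L^s_{loc}$ for $s<6$. Now (4) gives (E).

Define $h^\varepsilon$ by
$$h^\varepsilon_x=u^\varepsilon,\qquad h_t^\varepsilon=-(u^\varepsilon)^3+\varepsilon u_x^\varepsilon+\delta u^\varepsilon_{xx},\qquad h^\varepsilon(0,0)=0.$$
By (3), a subsequence converges locally uniformly to a potential $h$ as in (P).

### An exact exponential identity

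Let $\phi$ be smooth, and set
$$k=\sqrt{2/\delta},\qquad c=\phi_x,\qquad z=u^\varepsilon-c,\qquad \rho=e^{k(h^\varepsilon-\phi)}.$$
Direct differentiation gives
$$\rho_t-\mathcal L\rho=k\rho\big[-(c+z)^3-\phi_t+\mathcal L\phi-\varepsilon kz^2-3\delta kzz_x-\delta k^2z^3\big].$$
We have $\delta k^2=2$, $\varepsilon k=3\alpha_\varepsilon$, $\rho_x=kz\rho$ and $(z^2\rho)_x=(2zz_x+kz^3)\rho$. Therefore
$$\boxed{\;\rho_t+3c^2\rho_x+3(z^2\rho)_x-\mathcal L\rho=-k\rho\big[\phi_t+c^3-\mathcal L\phi+3(c+\alpha_\varepsilon)z^2\big].\;} \tag{6}$$

Suppose the first inequality of (K) fails at $P\in S^\circ$. We may assume that the maximum is strict and equals zero. At $P$, the numbers $c+\alpha$ and $\phi_t+c^3$ have the same strict sign. So on a small disc around $P$, for small $\varepsilon$, the bracket in (6) has a fixed sign and absolute value at least some $a>0$.

Take a cutoff $\chi\ge0$ supported in that disc and equal to $1$ near $P$. There is $b>0$ such that, for small $\varepsilon$, we have $h^\varepsilon-\phi\le-2b$ on $\operatorname{supp}\nabla\chi$, and $h^\varepsilon-\phi\ge-b$ on a fixed neighbourhood of $P$.

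Multiply (6) by $\chi$ and integrate by parts. On the left, the only term without a derivative of $\chi$ is $-6\iint cc_x\chi\rho$. Since $z$ is bounded in $L^2_{loc}$,
$$(ka-C)\iint\chi\rho\le Ce^{-2kb},\qquad\text{whereas}\qquad\iint\chi\rho\ge C^{-1}e^{-kb}.$$
This is impossible as $k\to\infty$. The second inequality of (K) follows by replacing $u^\varepsilon$ with $-u^\varepsilon$. Thus $u$ is $\alpha$-admissible.

Every $u_0\in L^2\cap L^4$ has approximations as in Theorem 2: cut off at infinity and mollify at scale $\varepsilon$. So Theorems 1 and 2 both follow once we prove (2).

## 4. Uniqueness and stability

The potential of an admissible solution is not in general a viscosity solution. We show that it can fail to be one only on certain ridges. We then compare the ridges of two solutions.

Put
$$\xi=x-\alpha^2t,\qquad p=\alpha\xi+h,\qquad q=\alpha\xi-h,\qquad G(z)=(z-\alpha)^3+\alpha^3.$$
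Then
$$p+q=2\alpha\xi, \tag{7}$$
and $u\mapsto-u$ exchanges $p$ and $q$. The function $G$ is strictly increasing and is concave on $(-\infty,0]$. Also $G(0)=0$ and $G'(0)=3\alpha^2$.

Let $g$ denote either $p$ or $q$. It satisfies $g_t+G(g_x)=0$ almost everywhere, and sub- and supersolutions in this section refer to this equation. Condition (K) becomes
$$\psi_x\,(\psi_t+G(\psi_x))\le0\quad\text{at local maxima of }g-\psi, \tag{8}$$
$$(\psi_x-2\alpha)(\psi_t+G(\psi_x))\le0\quad\text{at local minima of }g-\psi. \tag{9}$$

By weak lower semicontinuity, $\|h_x(\cdot,t)\|_4\le M$ for every $t$. So $g$ is uniformly continuous, with modulus $\omega(r)=\alpha r+Mr^{3/4}$ in $x$, and
$$g(x+r,t)-g(x,t)\ge\alpha r-Mr^{3/4}\qquad(r\ge0). \tag{10}$$

### 4.1 Paths and envelopes

A *path* is a continuous function of time, identified with its graph.

**Lemma 4.**

1. If $g(x,t)>\ell$, there is a path on $[0,T]$ through $(x,t)$ on which $g>\ell$.
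2. If $g(x,t)<\ell$, there is a path on $[0,t]$ ending at $(x,t)$ on which $g<\ell$.

*Proof.* Consider a rectangle $[a,b]\times[s_1,s_2]\subset S$ and $\eta>0$. By (8), $g-\psi$ has no interior maximum for
$$\psi=\eta x+\frac{\eta}{s_2-t}\qquad\text{or}\qquad\psi=-\eta x+\frac\eta{t-s_1}.$$
By (9), it has no interior minimum for $\psi=-\eta/(s_2-t)$. Let $\eta\to0$. The maximum of $g$ is then attained on the union of the sides and the bottom, and also on the union of the sides and the top. The minimum is attained on the union of the sides and the bottom.

For (1), suppose $g(x,t)\ge\ell+3\eta$. Choose $\tau>0$ such that $|g(y,s)-g(y,s')|<\eta$ whenever $|s-s'|\le\tau$. Let $I$ be the component of $\{g(\cdot,t)>\ell+\eta\}$ containing $x$, and let $|t'-t|\le\tau$. Then $g>\ell$ on $I$ at all times between $t$ and $t'$.

There is $x'\in I$ with $g(x',t')\ge\ell+3\eta$. If $I$ is unbounded, this follows from (10). Otherwise it follows from the maximum principles above, because $g<\ell+2\eta$ on the sides. Join $(x,t)$ to $(x',t')$ by a segment, and iterate with the same $\eta$ and $\tau$. Part (2) is proved in the same way, with $t'<t$. ∎

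Let $\Gamma$ be a path on $[0,t_1]$ on which $g\le\lambda$. The *envelope* of $(g,\Gamma,\lambda)$ is
$$Q(x,t)=\max\Big\{\lambda,\ \max_{x\le y\le\Gamma(t)}g(y,t)\Big\},$$
with $Q=\lambda$ for $x\ge\Gamma(t)$. It is continuous, and nonincreasing in $x$.

**Lemma 5.** The envelope is a supersolution in $\mathbb R\times(0,t_1)$. Moreover,
$$x\le\Gamma(t),\quad g(x,t)>\lambda\quad\Longrightarrow\quad x+3\alpha^2(t_1-t)<\Gamma(t_1). \tag{11}$$

*Proof.* We exploit concavity, in the manner of Barron and Jensen [3]. Fix $c\le0$, and let $\beta+vz$ be the tangent to $G$ at $c$. Then $G(z)\le\beta+vz$ for $z\le0$, so $\beta\ge0$. We claim that
$$Q(x_0-v\tau,t_0-\tau)\le Q(x_0,t_0)+\beta\tau\qquad(0\le\tau\le t_0\le t_1). \tag{12}$$

Put $r=x-x_0+v(t_0-t)$. On the bounded set $\{r>0,\ x\le\Gamma(t),\ 0<t\le t_0\}$, consider
$$\psi=Q(x_0,t_0)+\beta(t_0-t)+\eta/r+\eta/t.$$
The difference $g-\psi$ is negative on $\Gamma$ and at $t=t_0$. It tends to $-\infty$ as $r\to0$ or $t\to0$. Also $\psi_x<0$ and
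$$\psi_t+G(\psi_x)\le\psi_t+\beta+v\psi_x=-\eta/t^2<0,$$
so (8) excludes an interior maximum. Hence $g\le\psi$, and letting $\eta\to0$ gives (12).

If $Q-\phi$ has a local minimum at $(x_0,t_0)$, then $c=\phi_x(x_0,t_0)\le0$. With this $c$, (12) gives $0\le\phi_t+vc+\beta=\phi_t+G(\phi_x)$.

With $c=0$, (12) says that $Q$ is nondecreasing in time along lines of speed $3\alpha^2$. This gives (11). ∎

### 4.2 Away from ridges

The *ridge set* $\mathcal R(g)$ consists of the points of $S$ every neighbourhood of which contains a triple $(a,t),(x,t),(b,t)$ with
$$a<x<b,\qquad g(x,t)>\max\{g(a,t),g(b,t)\}. \tag{13}$$
It is closed. Near any other point, each $g(\cdot,t)$ is quasiconvex.

**Lemma 6.** The function $g$ is a subsolution in $S^\circ\setminus\mathcal R(g)$.

*Proof.* Let $g-\psi$ have a strict local maximum, equal to zero, at $P=(x_0,t_0)\notin\mathcal R(g)$. If $\psi_x(P)>0$, use (8).

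*The case $\psi_x(P)<0$.* For $x_1$ slightly larger than $x_0$, we have $g(x_1,t_0)<g(P)$. Hence $g(x,t)>g(x_1,t)$ for $(x,t)$ near $P$. By quasiconvexity, $g$ is nonincreasing in $x$ near $P$.

By symmetry take $g=q$, so that $u\ge\alpha$ near $P$. With $\phi=\alpha\xi-\psi$, the function $h-\phi$ has a strict local minimum zero at $P$, and $c:=\phi_x(P)>0$. We must show $\phi_t(P)+c^3\ge0$. Suppose this fails.

We adapt the single-entropy argument of De Lellis, Otto and Westdickenberg [8]; see also Panov [18]. Set
$$z=u-c,\qquad E=\tfrac12z^2,\qquad F=\tfrac32c^2z^2+2cz^3+\tfrac34z^4.$$
Then $E_t+F_x\le0$ by (E). Near $P$,
$$D:=zF-E\,(u^3-c^3)=\tfrac14(u+c)z^4\ge\tfrac c4z^4.$$
For small $\eta>0$, test with $(\eta-h+\phi)_+$, restricted to a small disc around $P$. Mollification justifies this, because $u\in L^5_{loc}$. If $\Omega_\eta$ is the set where the test function is positive, we get
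$$0\le\iint_{\Omega_\eta}\big[-D+E\,(\phi_t+c^3)+F\,(\phi_x-c)\big]. \tag{14}$$
The sets $\Omega_\eta$ shrink to $P$, and $|F|\le C(z^2+z^4)$. So for small $\eta$, the integrand is negative wherever $z\ne0$. Thus $u=c$ near $P$. Then $h$ is affine there and $\phi_t(P)=-c^3$, a contradiction.

*The case $\psi_x(P)=0$.* We translate the test function, a device from level set equations [5]. Suppose $\psi_t(P)>0$. By Taylor's formula, we may assume that $\psi=a(t)+N(x-x_0)^2$ with $a'(t_0)>0$. We may also assume that the maximum is strict on a small closed rectangle $B$ around $P$, whose horizontal sections contain no triple (13). Let
$$m(s)=\max_B\,[g-a(t)-N(x-s)^2].$$
As $s\to x_0$, the maximizers tend to $P$. At a maximizer with $x\ne s$, the previous cases give $a'(t)+G(2N(x-s))\le0$, which is impossible for $s$ near $x_0$. So all maximizers have $x=s$. Hence $m(s')\ge m(s)-N(s-s')^2$ for $s,s'$ near $x_0$. It follows that $m\equiv0$ there, so $g(x,t)\le a(t)$ near $P$.

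The quasiconvex function $g(\cdot,t_0)$ therefore has a local maximum at $x_0$. It must equal $a(t_0)$ on a short interval $I$ with endpoint $x_0$.

The variation of a quasiconvex function is at most twice its oscillation. So $\|g_x(\cdot,t)\|_{L^1(I)}\to0$ as $t\to t_0$. By the $L^4$ bound, $\|G(g_x(\cdot,t))\|_{L^1(I)}\to0$ as well. Therefore
$$|I|\,\big(a(t_0)-a(t_0-\tau)\big)\le\int_I\big(g(x,t_0)-g(x,t_0-\tau)\big)\,dx=o(\tau),$$
contradicting $a'(t_0)>0$. ∎

### 4.3 Proof of (2)

Let $(g,\tilde g)$ be either $(p,\tilde p)$ or $(q,\tilde q)$. By (3), $\limsup_{|x|\to\infty}|g-\tilde g|\le\theta$ uniformly in $t$.

A *configuration* consists of such a pair, a time $t_0$, levels $\ell$ and $\tilde\ell\ge\ell-\theta$, paths $\Pi,\tilde\Pi$ on $[0,t_0]$ with $\Pi(0)=\tilde\Pi(0)$, and points $a,b$, such that
$$g>\ell\ \text{on }\Pi,\qquad a<\Pi(t_0),\qquad g(a,t_0)<\ell,$$
$$\tilde g>\tilde\ell\ \text{on }\tilde\Pi,\qquad b>\tilde\Pi(t_0),\qquad\tilde g(b,t_0)<\tilde\ell.$$
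Let $\sigma$ be the least nonnegative number such that $a-b\le\sigma$ in every configuration. It measures how far a superlevel component of one solution can run ahead of the corresponding component of the other.

In any configuration, Lemma 4 gives a path ending at $(b,t_0)$ on which $\tilde g<\tilde\ell$. It cannot meet $\tilde\Pi$, so it stays to its right. By (11),
$$\tilde\Pi(t)<X(t):=b-3\alpha^2(t_0-t). \tag{15}$$
In particular $y:=\Pi(0)<b$. Also $g(a,t_0)<g(y,0)\le g(y,t_0)+C$, so (10) bounds $a-y$ from above, uniformly. Hence $\sigma<\infty$.

**Step 1: comparison with a shifted envelope.** *Let $\Gamma,\tilde\Gamma$ be paths on $[0,t_1]$ with $\Gamma(0)\le\tilde\Gamma(0)$. Suppose $g\le\lambda$ on $\Gamma$ and $\tilde g\le\lambda-\theta$ on $\tilde\Gamma$. Let $\tilde Q$ be the envelope of $(\tilde g,\tilde\Gamma,\lambda-\theta)$. Then*
$$g(x,t)\le W(x,t):=\tilde Q(x-\sigma,t)+\theta\qquad\text{for }x\le\Gamma(t). \tag{16}$$

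We have $W\ge\lambda$ everywhere, and $W\ge\tilde g+\theta$ to the left of $\tilde\Gamma$. So (16) holds on $\Gamma$, at $t=0$, and asymptotically as $x\to-\infty$. By Lemmas 5 and 6 and the comparison principle, it suffices to prove (16) at ridge points with $0<t<t_1$, $x<\Gamma(t)$ and $g>\lambda$.

Take a triple (13) near such a point, and a level $\ell>\lambda$ with
$$\max\{g(a,t),g(b,t)\}<\ell<g(x,t).$$
Lemma 4 gives a path $\Pi$ through $(x,t)$ on which $g>\ell$. It then gives a path $\tilde\Pi$ starting at $\Pi(0)$ on which $\tilde g>\ell-\theta$. Since $\ell>\lambda$, the path $\Pi$ stays to the left of $\Gamma$. Hence $\tilde\Pi$ starts, and stays, to the left of $\tilde\Gamma$.

Let $x'<a-\sigma$. We claim that $\tilde Q(x',t)\ge\ell-\theta$. This is clear if $x'\le\tilde\Pi(t)$. Otherwise, the definition of $\sigma$ forces $\tilde g(\cdot,t)\ge\ell-\theta$ on $[\tilde\Pi(t),x']$. That interval cannot contain $\tilde\Gamma(t)$, so $x'<\tilde\Gamma(t)$ and the claim follows.

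Thus $W(a,t)\ge\ell$. Shrinking the triple to the ridge point proves (16).

**Step 2: $\sigma\le\theta/\alpha$.** Suppose not. Choose $d\in(0,\sigma)$ so close to $\sigma$ that
$$2\theta+\omega(\sigma-d)\le2\alpha d. \tag{17}$$
There is a configuration with $a-b>d$. By symmetry, we may assume that it concerns $(p,\tilde p)$. The set
$$\Omega=\{(x,t):\ 0\le t\le t_0,\ \ X(t)+d<x<\Pi(t),\ \ p(x,t)<\ell\}$$
is open in $\mathbb R\times[0,t_0]$ and contains $(a,t_0)$. By (15), it does not meet $t=0$.

*We claim that $q$ is nondecreasing in $x$ on $\Omega$.* Otherwise there are points $(x_1,t_1),(x_2,t_1)\in\Omega$ and a level $\lambda$ with
$$x_1<x_2,\qquad q(x_1,t_1)>\lambda>q(x_2,t_1).$$
Put $\xi_2=x_2-\alpha^2t_1$. By (7),
$$\lambda>2\alpha\xi_2-\ell. \tag{18}$$
We will apply Step 1 to $(q,\tilde q)$.

Let $\Gamma_0$ be a path on $[0,t_1]$ ending at $(x_2,t_1)$ on which $q<\lambda$, and put $\Gamma=\min(\Gamma_0,\Pi)$. Then $\Gamma(t_1)=x_2$ and $\Gamma(0)\le\tilde\Pi(0)$.

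Moreover $q\le\lambda$ on $\Gamma$. Indeed, suppose $\Pi(t)\le\Gamma_0(t)$ and $q(\Pi(t),t)>\lambda$. Then (11), applied to $\Gamma_0$, gives $\Pi(t)+3\alpha^2(t_1-t)<x_2$. So $\xi<\xi_2$ at that point, and $q=2\alpha\xi-p<2\alpha\xi_2-\ell<\lambda$, a contradiction.

On $\tilde\Pi$, for $t\le t_1$, (15) gives $\xi<X(t_1)-\alpha^2t_1<\xi_2-d$. Using (7), (18) and (17), we obtain on this path
$$\tilde q<2\alpha(\xi_2-d)-\ell+\theta<\lambda+\theta-2\alpha d\le\lambda-\theta-\omega(\sigma-d). \tag{19}$$
So Step 1 applies with $\tilde\Gamma=\tilde\Pi$. Since $x_1-\sigma>\tilde\Pi(t_1)-(\sigma-d)$, (19) also shows that $\tilde Q(x_1-\sigma,t_1)=\lambda-\theta$. Now (16) gives $q(x_1,t_1)\le\lambda$, a contradiction. This proves the claim.

By the claim and (7), $p_x\le2\alpha$ almost everywhere in $\Omega$. Hence
$$p_t+3\alpha^2p_x=p_x^2(3\alpha-p_x)\ge0$$
in distributions in the interior of $\Omega$. As $p$ is continuous, it is nondecreasing in time along every segment of speed $3\alpha^2$ in $\Omega$.

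Follow the line of that speed backward from $(a,t_0)$. Along it, $x-X(t)$ is constant. While the line remains in $\Omega$, we have $p\le p(a,t_0)<\ell$, so it reaches neither $\Pi$ nor the level $p=\ell$. It therefore remains in $\Omega$ down to $t=0$, which is impossible.

Steps 1 and 2 also hold with the two solutions exchanged.

**Step 3: comparison on ridges.** *Put $s=\theta/\alpha$ and $\Theta=\theta+\omega(s)$. Then $g\le\tilde g+\Theta$ on $\mathcal R(g)$.*

Take a triple (13), and a level $\ell$ strictly between its two sides. As in Step 1, take a path $\Pi$ through $(x,t)$ with $g>\ell$, and a path $\tilde\Pi$ from $\Pi(0)$ with $\tilde g>\ell-\theta$. We show that $\tilde g(\cdot,t)\ge\ell-\theta$ somewhere in $[a-s,b+s]$.

- If $\tilde\Pi(t)$ lies in this interval, there is nothing to prove.
- If $\tilde\Pi(t)<a-s$, Step 2 gives $\tilde g(\cdot,t)\ge\ell-\theta$ on $(\tilde\Pi(t),a-s)$, and hence at $a-s$.
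- If $\tilde\Pi(t)>b+s$, use Step 2 with the solutions exchanged and with levels $\ell-\theta$ and $\ell$. Since $g(b,t)<\ell$, it gives $\tilde g(\cdot,t)\ge\ell-\theta$ on $(b+s,\tilde\Pi(t))$, and hence at $b+s$.

Shrinking the triple proves the assertion.

**Step 4: conclusion.** We have $h-\tilde h=p-\tilde p=\tilde q-q$. By Step 3 and its exchanged version, this is at most $\Theta$ on the closed set $\mathcal R(p)\cup\mathcal R(\tilde q)$.

Off that set, $p$ and $\tilde q$ are subsolutions by Lemma 6. Since $G(2\alpha-z)=2\alpha^3-G(z)$, the function $\tilde p=2\alpha\xi-\tilde q$ is a supersolution there. The comparison principle gives $p\le\tilde p+\Theta$ on $S$.

Finally, $\Theta=2\theta+M(\theta/\alpha)^{3/4}$. Exchanging the solutions proves (2), and with it Theorems 1 and 2. ∎

## 5. Proof of Theorem 3

Passing to subsequences and using the reflection $u(x,t)\mapsto-u(-x,t)$, we may assume $\delta>0$. Put $\hbar=\sqrt{2\delta}$ and
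$$V(x,t)=\kappa+\tfrac13u^\varepsilon(x-3\kappa t,t),$$
where the constant $\kappa>2$ is so large that $V(\cdot,0)\ge2$ for all $\varepsilon$. Then $V_t+3VV_x=\mathcal LV$. Let $\bar V\ge2$ be the same transform of the Kruzhkov solution. We mostly omit the index $\varepsilon$.

### 5.1 A spectral minimum principle and an exact entropy inequality

**Lemma 7.** For all $t\ge0$, the operator $A(t)=-\hbar^2\partial_x^2+V(\cdot,t)$ satisfies $A(t)\ge2$.

*Proof.* The bottom $\lambda(t)$ of the spectrum is continuous, and $\lambda(0)\ge2$. When $\lambda(t)<\kappa$, it is a simple isolated eigenvalue. If $\psi$ is the normalized eigenfunction, then $\lambda'=\int V_t\psi^2$.

The terms $-3VV_x+\delta V_{xxx}$ contribute zero, by the isospectrality of the KdV flow. Thus $\lambda'=\varepsilon\int V_{xx}\psi^2$. By the variational principle, $a\mapsto\int V(x+a,t)\psi(x)^2dx$ is minimal at $a=0$. So $\int V_{xx}\psi^2\ge0$, and $\lambda'\ge0$. ∎

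For $j=0,1$, let $\psi_j$ be the Jost solution of $A\psi_j=j\psi_j$ that decays at $-\infty$. It is positive, because $j$ lies below the spectrum. The functions $r_j=\hbar\,\partial_x\log\psi_j$ are smooth in $(x,t)$ and satisfy
$$r_j^2+\hbar\,\partial_xr_j=V-j. \tag{20}$$
As $x\to-\infty$, they tend to $\sqrt{\kappa-j}$ and their derivatives stay bounded.

The difference $r_0-r_1$ is positive near $-\infty$, and its derivative would be $1/\hbar$ at any zero. So $r_0>r_1$ everywhere. Write $r=r_0$ and $\gamma=1/(r_0-r_1)>0$. Then
$$\gamma^2+\hbar\gamma_x=2r\gamma-1. \tag{21}$$

Put $\mu=r_t+(r^3)_x-\mathcal Lr$. Substituting Miura's transformation [17], $V=r^2+\hbar r_x$, into the equation for $V$ gives
$$2r\mu+\hbar\mu_x=2\varepsilon r_x^2. \tag{22}$$
So $\psi_0^2\mu$ is nondecreasing in $x$, and it vanishes at $-\infty$. Hence
$$\mu\ge0. \tag{23}$$

**Lemma 8.** Suppose $V$ is bounded in $L^s_{loc}(S)$ for some $s>2$. Suppose also that either $\hbar V_x\to0$ in $L^2_{loc}$, or $V$ converges in $L^2_{loc}$. Put $w=\sqrt{\max(V,1)}$. Then:

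1. $r_0$, $r_1$ and $\gamma$ are bounded in $L^{2s}_{loc}$;
2. $\hbar\,\partial_xr_j\to0$ in $L^{s'}_{loc}$ for every $s'<s$;
3. $V-w^2\to0$ and $r-w\to0$ locally in measure.

*Proof.* Let $\chi\ge0$ be a cutoff. Multiply (20) by $\chi^{2s}|r_j|^{2s-2}$ and integrate by parts:
$$\iint|\chi r_j|^{2s}\le\iint\chi^2|V-j|\,|\chi r_j|^{2s-2}+C\hbar\iint|\chi_x|\,|\chi r_j|^{2s-1}.$$
Young's inequality bounds $r_j$. The same argument applied to (21) bounds $\gamma$.

By (20), $\hbar\,\partial_xr_j$ is bounded in $L^s_{loc}$. It tends to zero in distributions, hence weakly. Multiplying (20) by it gives
$$\iint\chi(\hbar\,\partial_xr_j)^2=\iint\chi V\hbar\,\partial_xr_j+\hbar\iint\chi_x(jr_j+r_j^3/3).$$
The right side tends to zero under either hypothesis; under the first, integrate by parts. Interpolation gives (2).

Thus $V-1-r_1^2\to0$ locally in measure, which implies $V-w^2\to0$ and $r^2-w^2\to0$. Also $r_0^2-r_1^2\to1$, whereas $r_0\le0$ would imply $r_0^2<r_1^2$. So $r>0$ outside a set whose local measure tends to zero, and (3) follows. ∎

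### 5.2 Convergence when $\delta=o(\varepsilon)$

*Bounds.* The function $v=V-\kappa$ satisfies
$$(v^2/2)_t+\big(\tfrac32\kappa v^2+v^3+\tfrac32\delta v_x^2\big)_x=\mathcal L(v^2/2)-\varepsilon v_x^2.$$
So $v$ is bounded in $L^\infty_tL^2_x$, and $\sqrt\varepsilon V_x$ is bounded in $L^2(S)$. In particular $\hbar V_x\to0$ in $L^2(S)$.

Multiplying by $1-\tanh x$ gives the signed bound $\iint_Sv^3\operatorname{sech}^2x\le C$. Testing Lemma 7 on $V_-=\max(-V,0)\in H^1$ gives
$$\int V_-^3\,dx\le\hbar^2\int V_x^2\,dx.$$
Together these bound $V$ in $L^3_{loc}(S)$. Lemma 8 therefore applies with $s=3$.

*Mollification.* Let $J$ be a nonnegative mollifier in $x$, at a scale $\ell$ with $\varepsilon+\hbar\ll\ell\ll\sqrt\varepsilon$. Translations of size $\ell$ change $w$ by $O(\ell/\sqrt\varepsilon)$ in $L^2$. Since $w$ is bounded in $L^6_{loc}$, they change it by $o(1)$ in $L^5_{loc}$. The operators $\varepsilon\partial_xJ$ and $\delta\partial_x^2J$ have kernels tending to zero in $L^1$.

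Write $o_m$ for a term tending to zero in $L^{5/m}_{loc}$. Define $R$, $B$ and $H^\varepsilon$, with $H^\varepsilon(0,0)=0$, by
$$R=Jr=w+o_1,\qquad B=J(r^3-\varepsilon r_x-\delta r_{xx})=w^3+o_3,$$
$$H_x^\varepsilon=JV=w^2+o_2,\qquad H_t^\varepsilon=J\big(-\tfrac32V^2+\varepsilon V_x+\delta V_{xx}\big)=-\tfrac32w^4+o_4.$$
By (23), $R_t+B_x\ge0$.

By (3), along a subsequence $H^\varepsilon\to H$ locally uniformly. We may assume that $w$ generates a Young measure on $[1,\infty)$, whose averages we write as $\langle\cdot\rangle$. Then $H_x=\langle w^2\rangle\ge1$ and $H_t=-\frac32\langle w^4\rangle$. By Jensen's inequality and mollification, $H$ is a subsolution of
$$H_t+\tfrac32H_x^2=0. \tag{24}$$

*The supersolution property.* Suppose $H-\phi$ has a strict local minimum zero at $P\in S^\circ$. Then $\phi_x(P)=c^2$ for some $c\ge1$. Suppose, for a contradiction, that $\phi_t(P)+\frac32c^4<0$. We have
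$$(H^\varepsilon_x-2cR+c^2)_t+\big(-H^\varepsilon_t-2cB+\tfrac12c^4\big)_x\le0.$$
Test with $\frac12(\eta-H^\varepsilon+\phi)_+^2$, restricted to a small disc around $P$, with $\eta>0$ small. The two products $H^\varepsilon_xH^\varepsilon_t$ cancel exactly. All remaining terms have degree at most five in $w$, so they pass to the limit. We obtain
$$0\le\iint(\eta-H+\phi)_+\Big\langle-D+E\,\big(\phi_t+\tfrac32c^4\big)+F\,(\phi_x-c^2)\Big\rangle,$$
where now
$$E=(w-c)^2,\qquad F=\tfrac12(w-c)^2(3w^2+2cw+c^2),$$
$$D=F\,(w^2-c^2)-\tfrac32E\,(w^4-c^4)=c(w+c)(w-c)^4.$$
We have $|F|\le C(E+D)$. As in (14), for small $\eta$ the expression being averaged is negative unless $w=c$. So the Young measure is the point mass at $c$ near $P$. Then $H$ is affine there and $\phi_t(P)=-\frac32c^4$, a contradiction.

*Identification.* Thus $H$ is a viscosity solution of (24). So is the potential $\bar H$ of $\bar V$, and it has the same initial values. The $L^2$ bounds show that $H_t+\frac32\kappa^2$ and $\bar H_t+\frac32\kappa^2$ lie in $L^1(S)+L^2(S)$. By (3), $H-\bar H\to0$ as $|x|\to\infty$, and the comparison principle gives $H=\bar H$.

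Consequently $\langle w^2\rangle=\bar V$ and $\langle w^4\rangle=\bar V^2$, so the Young measure is a point mass. Hence $V\to\bar V$ in $L^s_{loc}(S)$ for $s<3$. The limit does not depend on the subsequence, and $T$ is arbitrary.

### 5.3 Necessity

Suppose that $V\to\bar V$ in $L^s_{loc}$ for all $s<3$, and that $\varepsilon\le C\delta$ along a subsequence. By Lemma 8, $\gamma$ is bounded in $L^5_{loc}$ and $\hbar r_x\to0$ in $L^{5/2}_{loc}$. Hence $\varepsilon\gamma r_x^2\to0$ in $L^1_{loc}$.

Lemma 8 also gives
$$\mu\to\bar\mu:=(\bar V^{1/2})_t+(\bar V^{3/2})_x$$
in distributions on $\{t>0\}$. Being nonnegative, $\mu$ is bounded in $L^1_{loc}$ there.

Equations (21) and (22) give
$$(1+\gamma^2)\mu+\hbar(\gamma\mu)_x=2\varepsilon\gamma r_x^2.$$
Multiply by $\chi^2$, where $\chi\in C_c^\infty(\{t>0\})$, and use $2\hbar\chi\chi_x\gamma\le\chi^2\gamma^2+\hbar^2\chi_x^2$:
$$\iint\chi^2\mu\le2\varepsilon\iint\chi^2\gamma r_x^2+\hbar^2\iint\chi_x^2\mu\longrightarrow0.$$
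Thus $\bar\mu=0$, which says that $\bar V$ conserves the strictly convex entropy $-\sqrt V$.

In an entropy solution of the Burgers equation, any discontinuity at a positive time propagates as a shock and dissipates every strictly convex entropy [7, Ch. 11]. So $u$ is continuous for $t>0$. Its characteristics are then straight lines that never meet, and therefore each $u(\cdot,t)$ is nondecreasing. Since $u(\cdot,t)\in L^2$, we get $u=0$ and $u_0=0$. This completes the proof of Theorem 3. ∎
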